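# Exact Euclidean k-means needs time $n^{\Omega(kd)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1994, Inaba, Katoh and Imai showed that Euclidean $k$-means on $n$ points in $\mathbb R^d$ can be solved in time $n^{O(kd)}$. We prove that, under the Exponential Time Hypothesis (ETH), this exponent is optimal up to a constant factor for $k\ge2$ and $d\ge3$, even when $kd$ grows like a small power of $n$. The same holds for $k$-median. This answers a question of Cohen-Addad, Karthik, Saulpic and Schwiegelshohn, and of Karthik and Minzer. The proof builds on the polygon encoding that Knauer, König and Werner used for norm maximization. As a second application, we raise the ETH lower bound for deciding nonnegative rank $r$ from $n^{\Omega(r)}$ to $n^{\Omega(r^2)}$, matching Moitra's algorithm.

## 1. Introduction

For a set $P$ of $n$ points in $\mathbb R^d$ and integers $k,z\ge1$, let

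$$\mathrm{OPT}(P)=\min_{c_1,\dots,c_k\in\mathbb R^d}\ \sum_{p\in P}\min_t|p-c_t|^z,$$

where $|\cdot|$ is the Euclidean norm. The case $z=2$ is $k$-means, and $z=1$ is $k$-median.

Inaba, Katoh and Imai [IKI] solve $k$-means with $O(n^{kd+1})$ operations by enumerating Voronoi partitions. The same enumeration works for $k$-median, up to the precision with which 1-medians are computed. Cohen-Addad, Karthik, Saulpic and Schwiegelshohn [CKSS] raised the problem of proving a matching lower bound. Karthik and Minzer [KM, §1.3] state it as follows:

> Is there an exact algorithm for Euclidean $k$-means or Euclidean $k$-median on $n$ points in $\mathbb R^d$ with running time $n^{o(kd)}$?

### Best previous results

- Cohen-Addad, de Mesmay, Rotenberg and Roytman [CMRR] excluded time $n^{o(k)}$ in $\mathbb R^4$ under ETH. Their result is for the discrete problem, where centers come from a given list.
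- [CKSS] excluded the exponents $(k\sqrt d)^{1-\beta}$ and $d^{1-\beta}$, for every $\beta>0$, under a new hypothesis. [KM] refuted that hypothesis in the required regime.
- [KM] excluded the exponents $(k^{1-\alpha}d^{(1+\alpha)/2})^{1-\beta}$, for $\alpha\in[0,1]$, under a weakening of ETH called Almost ETH. They need $d$ to be at least polylogarithmic in $n$ and less than $k^2$. In that range these exponents are below $k\sqrt d$.
- Bai, Fomin and Xu [BFX] solve planar $k$-means in time $n^{O(k/(\log k)^{2/3})}$. I know their paper only through the account in [Tan]. Its title also announces hardness beyond the plane, so I claim no priority for the special case of constant $d$.

### New results

**Theorem 1.** Fix an integer $z\ge1$ and assume ETH. There are constants $\delta,\gamma,D_0>0$ with the following property. Let $k=k(n)\ge2$ and $d=d(n)\ge3$ be integer functions, possibly constant, computable in time $O(n)$. Suppose that $D(n)=k(n)d(n)$ satisfies

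$$D_0\le D(n)\le n^\gamma\qquad\text{and}\qquad D(n+1)\le4D(n)$$

for all large $n$. Then no algorithm with running time $O(n^{\delta kd})$, given $n$ distinct points in $\{-n^4,\dots,n^4\}^d$ and a rational $\tau$, distinguishes $\mathrm{OPT}\le\tau$ from $\mathrm{OPT}>(1+1/n)\tau$.

In particular, neither $k$-means nor $k$-median has an $f(k,d)\,n^{o(kd)}$ algorithm, for any function $f$. No relation between $k$ and $d$ is required. The points are unweighted, and the gap shows that the hardness does not come from numerical precision.

The condition $d\ge3$ is necessary for $k$-means by [BFX]. Some upper bound on $kd$ is also necessary, because exhaustive search takes time $k^n\,\mathrm{poly}(n,d)$. We do not optimize $\delta$ or $\gamma$.

**Corollary 2.** Both problems are W[1]-hard parameterized by $d$ when $k=2$, and parameterized by $k$ when $d=3$.

The same approach closes a second gap. The *nonnegative rank* of a matrix $M\ge0$ is the least inner dimension of a factorization of $M$ into two nonnegative matrices. Moitra [Moi] decides whether it is at most $r$ in time $n^{O(r^2)}$ for fixed $r$. To my knowledge, the best previous lower bound is that of Arora, Ge, Kannan and Moitra [AGKM], who excluded time $n^{o(r)}$ under ETH.

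**Theorem 3.** Assume ETH. There are $\delta,r_0>0$ such that, for every fixed $r\ge r_0$, the following problem has no $O(n^{\delta r^2})$ algorithm: given a matrix of rank $r$ with at most $n$ rows, at most $n$ columns and entries in $\{0,\dots,n\}$, decide whether its nonnegative rank is $r$.

### The method

Knauer, König and Werner [KKW] encode a choice among many values by a polygon that touches a strictly convex curve once for each value. Squared norms add, so a single threshold on a norm forces many such choices at once. Each choice costs only a constant number of dimensions.

We use the dual picture, a polygon circumscribed about a parabola:

$$x^2-\max_{s\in S}(2sx-s^2)=\operatorname{dist}(x,S)^2 .$$

Heavy points supply the squared norm, and light points near Voronoi boundaries supply the corners of the polygons. To fit $\Omega(kd)$ interacting choices into $k$ centers, we need three further steps:

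1. a routing argument that makes all interactions run along the rows and columns of a table (Section 2);
2. an identity showing that all the required parabolas add up to the plain Euclidean norm (Section 3);
3. a flattened moment curve on which every pair of centers can be compared in every required direction (Section 4).

Several ingredients have precedents. The routing combines Marx's embedding method [Mar] with the classical argument for Clos networks [Clo]. The moment curve was used for discrete clustering in [CMRR]. Sidon sets were combined with piecewise linear functions in [FGHS]. The case $k=2$ is related to norm maximization over zonotopes, recently shown to be W[1]-hard [D+, DJ].

## 2. Constraints along rows and columns

An *$(a,b)$-rook instance* has one variable for each cell of $[a]\times[b]$, each with a domain of size at most $q$. Two distinct cells are *adjacent* if they share a row or a column. Each adjacent pair has a relation listing its allowed pairs of values. The instance is *satisfiable* if some assignment respects all the relations.

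We use one standard consequence of ETH. It follows from the sparsification lemma [IPZ] and the linear-size reductions of [GJS].

**Fact.** Under ETH there is $s_*>0$ such that 3-colorability of $N$-vertex graphs of maximum degree at most 4 cannot be decided in time $O(2^{s_*N})$.

**Lemma 4.** Given such a graph $G$ and integers $a,b\ge1$, one can construct an $(a,b)$-rook instance with $q=3^{9\lceil N/(ab)\rceil}$ that is satisfiable if and only if $G$ is 3-colorable. The construction takes time $(abq)^{O(1)}$.

*Proof.* Let $t=\lceil N/(ab)\rceil$. Give each vertex a *home* cell, with at most $t$ vertices per cell. At most $4tb$ edges have an endpoint whose home lies in a given row.

Orient the edges arbitrarily and process them one at a time. Suppose that the endpoints of $uv$ have homes $(i,\alpha)$ and $(j,\beta)$. Choose a column $\lambda$ such that each of $(i,\lambda)$ and $(j,\lambda)$ has been used by fewer than $8t$ earlier edges. We say that $uv$ *uses* these two cells, which coincide if $i=j$.

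Such a column exists. Fewer than $4tb$ earlier edges use a cell of row $i$, and each uses only one cell of that row. So row $i$ excludes fewer than $b/2$ columns. The same holds for row $j$.

The *bag* of a cell contains the vertices whose home it is, together with $u$ for each edge $uv$ that uses it. Each bag has at most $9t$ vertices. The domain of a cell is the set of proper 3-colorings of the subgraph induced by its bag. For adjacent cells, allow a pair of colorings if they agree on common vertices and their union is proper.

A proper coloring of $G$ restricts to a satisfying assignment. Conversely, given a satisfying assignment, color each vertex as in its home cell. For an edge $uv$ as above, consecutive cells in the sequence

$$(i,\alpha),\ (i,\lambda),\ (j,\lambda),\ (j,\beta)$$

are equal or adjacent. The first three bags contain $u$, and the last contains $v$. So $u$ has the same color in the first three cells, and this color differs from that of $v$. ∎

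The next two sections prove the main reduction.

**Proposition 5.** For each integer $z\ge1$ there is a constant $C$ with the following property. Given $k\ge2$, $d\ge3$, a $(k-1,d-2)$-rook instance, and an integer $n\ge(kdq)^C$, one can compute in time $O(n^C)$ a set $P$ of $n$ distinct points in $\{-n^4,\dots,n^4\}^d$ and a rational $\tau$ such that:

- if the instance is satisfiable, then $\mathrm{OPT}(P)\le\tau$;
- otherwise, $\mathrm{OPT}(P)>(1+1/n)\tau$.

If some domain or relation is empty, we output any $n$ distinct grid points and $\tau=0$. From now on all domains and relations are nonempty.

**Conventions.** Put $b=d-2$. The word *poly* denotes a bound $(kdq)^{O(1)}$ whose exponent depends only on $z$. We write $O^*(x)$ for a scalar or vector of magnitude at most $\mathrm{poly}\cdot x$.

## 3. A squared norm plus hinges

Let

$$V=\{e_\alpha:\alpha\in[b]\}\ \cup\ \{e_\beta\pm e_\alpha:1\le\alpha<\beta\le b\}\subset\mathbb R^b .$$

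A *hinge* is a tuple $h=(i,j,v,m,w)$ with $1\le i<j\le k$, $v\in V$, $m\in\mathbb Q$ and $w$ a positive integer. For $u=(u_1,\dots,u_k)\in(\mathbb R^b)^k$, its value is

$$h(u)=w\cdot\min\{m-v\cdot u_i,\ -v\cdot u_j\}.$$

**Lemma 6.** In poly time one can compute a function

$$\Phi(u)=\Phi_0+K\sum_{t=1}^k|u_t-g_t|^2+\sum_{h\in\mathcal H}h(u),\qquad K=k(2b-1),\tag{1}$$

with the following properties. The list $\mathcal H$ has poly many hinges, and all coefficients are rationals with numerators and denominators $O^*(1)$. Moreover:

- (a) if the rook instance is satisfiable, then $\Phi(u)=0$ for some $u=O^*(1)$;
- (b) otherwise, $\Phi(u)\ge1/9$ for all $u$.

*Proof.* **Codes.** Label all pairs (cell, value) by distinct integers $\ell\in[M]$, where $M\le kdq$. Give label $\ell$ the code $\sigma(\ell)=\ell+2M\ell^2\le3M^3$. For $\ell\ne\ell'$, the difference

$$\sigma(\ell)-\sigma(\ell')=(\ell-\ell')\bigl(1+2M(\ell+\ell')\bigr)$$

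determines the ordered pair $(\ell,\ell')$. Indeed, its residue modulo $2M$ determines $\ell-\ell'$, and division then gives $\ell+\ell'$.

**Tests.** A *test* is a triple $\theta=(i,j,v)$ with $1\le i<j\le k$ and $v\in V$. Put $f_\theta(u)=v\cdot(u_i-u_j)$. Each test receives a nonempty set $S_\theta$ of integers:

- For $\theta=(i,k,e_\alpha)$, take the codes of the values of cell $(i,\alpha)$.
- For $\theta=(i,k,e_\beta-e_\alpha)$, take all $\sigma(\ell)-\sigma(\ell')$ such that $(\ell,\ell')$ is allowed for the cells $(i,\beta),(i,\alpha)$.
- For $\theta=(i,j,e_\alpha)$ with $j<k$, take all $\sigma(\ell)-\sigma(\ell')$ such that $(\ell,\ell')$ is allowed for the cells $(i,\alpha),(j,\alpha)$.
- For every other test, take all integers in $[-6M^3,6M^3]$.

Define

$$\Phi(u)=\sum_\theta\operatorname{dist}\bigl(f_\theta(u),S_\theta\bigr)^2+(2b-1)\Bigl|\sum_tu_t\Bigr|^2.\tag{2}$$

**Property (a).** Take a satisfying assignment. For $i<k$, let $x_i\in\mathbb Z^b$ list the codes assigned in row $i$, and let $x_k=0$. Put $u_t=x_t-\frac1k\sum_ix_i$. Then every term of (2) vanishes.

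**Property (b).** Suppose that $\Phi(u)<1/9$. Then each $f_\theta(u)$ is at distance less than $1/3$ from $S_\theta$. Assign to cell $(i,\alpha)$ the value whose code is nearest to $(u_i-u_k)_\alpha$.

For two adjacent cells, the difference of the chosen codes is at distance less than $1$ from the set of the corresponding test. It is an integer, so it belongs to that set. Since differences determine pairs, the chosen pair is allowed. Hence the instance is satisfiable.

**The form (1).** For $S=\{s_0<\dots<s_r\}$, put $m_l=(s_{l-1}+s_l)/2$ and $w_l=2(s_l-s_{l-1})$. Then $(x-s_l)^2-(x-s_{l-1})^2=w_l(m_l-x)$. Telescoping over the indices with $m_l<x$ gives

$$\operatorname{dist}(x,S)^2=(x-s_0)^2+\sum_{l=1}^rw_l\min\{0,m_l-x\}.\tag{3}$$

For $x=f_\theta(u)$ we have

$$\min\{0,m_l-x\}=v\cdot u_j+\min\{m_l-v\cdot u_i,\ -v\cdot u_j\}.$$

So each term of the sum in (3) is a hinge plus a linear function.

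It remains to identify the quadratic part of (2). For $y\in\mathbb R^b$ we have $\sum_{v\in V}(v\cdot y)^2=(2b-1)|y|^2$. The quadratic part is therefore

$$(2b-1)\Bigl(\sum_{i<j}|u_i-u_j|^2+\Bigl|\sum_tu_t\Bigr|^2\Bigr)=K\sum_t|u_t|^2 .$$

Thus $\Phi$ is the sum of $K\sum_t|u_t|^2$, poly many hinges, and an affine function with integer coefficients $O^*(1)$. Completing the squares gives (1). ∎

## 4. Realizing Φ as a clustering cost

We first build an instance with positive real weights. It depends on a parameter $\varepsilon>0$, which we fix at the end of Section 4.3. Until then, the polynomials hidden in $O^*$ do not depend on $\varepsilon$. We assume throughout that $\varepsilon$ is below a sufficiently small bound of the form $1/\mathrm{poly}$.

### 4.1 The weighted instance

Write $\mathbb R^d=\mathbb R^2\times\mathbb R^b$ and let $\omega=(1,2,\dots,b)$. Note that $1\le\omega\cdot v\le2b$ for all $v\in V$. For $t\in[k]$ define

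$$A_t=(t,\ t^2,\ \varepsilon t^3\omega),\qquad B_t=A_t+\varepsilon^2(0,0,g_t).$$

**Clouds.** Put $R=1/(16k)$ and $\kappa=z(d+z-2)R^{z-2}$. *Cloud $t$* consists of the $2d$ points $B_t\pm Re_l$, $l\in[d]$. Each has weight

$$W=\frac{K}{\kappa\varepsilon^4}.$$

Serving cloud $t$ from the center $B_t+x$ costs $W(2dR^z+\varphi(x))$, where

$$\varphi(x)=\sum_{l=1}^d\bigl(|x-Re_l|^z+|x+Re_l|^z\bigr)-2dR^z .$$

We claim that

$$\varphi(x)=\kappa|x|^2+O^*(|x|^3)\quad\text{for }|x|\le R/4,\tag{4}$$

$$\varphi(x)\ge|x|^2/\mathrm{poly}\quad\text{for }|x|\le1.\tag{5}$$

For (4), write $|x\pm Re_l|^z=R^z(1+\xi)^{z/2}$ with $\xi=\pm2x_l/R+|x|^2/R^2$. Here $|\xi|\le9/16$, so

$$(1+\xi)^{z/2}=1+\tfrac z2\xi+\tfrac{z(z-2)}8\xi^2+O(|\xi|^3).$$

Over the $2d$ points, the values $\xi$ sum to $2d|x|^2/R^2$, and their squares sum to $8|x|^2/R^2+O^*(|x|^4)$. This proves (4).

By (4), there is $r_1=1/\mathrm{poly}\le R/4$ such that $\varphi(x)\ge\kappa|x|^2/2$ for $|x|\le r_1$. The function $\varphi$ is convex and $\varphi(0)=0$. Hence $\varphi(x)\ge\kappa r_1|x|/2$ for $|x|\ge r_1$, and (5) follows.

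**Hinge points.** For each hinge $h=(i,j,v,m,w)$, put $\mu=(i+j)/(\omega\cdot v)$, so that $1/b\le\mu\le2k$. Define

$$p_h=\Bigl(ij(i+j)+\frac{\varepsilon\mu m}{j-i},\ \ \frac{1-(i+j)^2-2ij}{2},\ \ \frac\mu\varepsilon\,v\Bigr).$$

Expand $|p_h-A_t|^2$ and compare it with

$$(t-i)^2(t-j)^2=t^4-2(i+j)t^3+\bigl((i+j)^2+2ij\bigr)t^2-2ij(i+j)t+i^2j^2 .$$

This gives the exact identity

$$|p_h-A_t|^2=\rho_h^2+(t-i)^2(t-j)^2+2\varepsilon\mu m\,\frac{j-t}{j-i}+\varepsilon^2t^6|\omega|^2,\tag{6}$$

where

$$\rho_h^2=|p_h|^2-i^2j^2-\frac{2\varepsilon\mu mj}{j-i}=\frac{\mu^2|v|^2}{\varepsilon^2}+O^*(1).$$

In particular, $1\le\mu/(2\varepsilon)\le\rho_h\le2\mu/\varepsilon$. Give $p_h$ the weight

$$W_h=\frac{w}{z\,\mu\,\varepsilon\,\rho_h^{\,z-2}}.$$

The weighted instance consists of the $k$ clouds and the hinge points. It has an optimal solution, because the centers can be restricted to a ball containing all the points.

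### 4.2 Optimal centers are close to the points $A_t$

**Lemma 7.** Every optimal solution can be numbered so that $c_t=A_t+O^*(\varepsilon^2)$ for all $t$.

*Proof.* If $|c-B_t|\le1/4$ for some $t$, then $|p_h-c|\le2\rho_h$ by (6). So on each such ball, the function $c\mapsto W_h|p_h-c|^z$

- is at most $W_h(2\rho_h)^z=O^*(\varepsilon^{-3})$, and
- has Lipschitz constant at most $zW_h(2\rho_h)^{z-1}=O^*(\varepsilon^{-2})$.

The solution $(B_1,\dots,B_k)$ therefore costs at most

$$2dkWR^z+O^*(\varepsilon^{-3})\le2dW\,16^{-z}+O^*(\varepsilon^{-3}).$$

A solution with no center within $1/4$ of some $B_t$ pays at least $2dW(1/4-R)^z\ge2dW\,8^{-z}$ for cloud $t$. Since $W\ge\varepsilon^{-4}/\mathrm{poly}$, such a solution is not optimal.

The first coordinate of $B_t$ is $t$, so the $k$ balls of radius $1/4$ around the $B_t$ are disjoint. An optimal solution thus has exactly one center $c_t$ in each. Every point of cloud $t$ is within $1/4+R$ of $c_t$, and at distance at least $3/4-R$ from the other centers. So $c_t$ serves the whole cloud.

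Let $\Delta=\max_t|c_t-B_t|$. By optimality, (5) and the Lipschitz bound,

$$0\ \ge\ \mathrm{cost}(c_1,\dots,c_k)-\mathrm{cost}(B_1,\dots,B_k)\ \ge\ \frac{\Delta^2}{\varepsilon^4\,\mathrm{poly}}-\frac{\mathrm{poly}\cdot\Delta}{\varepsilon^2}.$$

Hence $\Delta=O^*(\varepsilon^2)$. Finally, $B_t=A_t+O^*(\varepsilon^2)$. ∎

### 4.3 The cost near the points $A_t$

Put

$$\Gamma=2dkWR^z+\sum_hW_h\rho_h^{\,z}-\Phi_0 .$$

**Lemma 8.** Let $c_t=A_t+\varepsilon^2(y_t,u_t)$, where $y_t\in\mathbb R^2$ and $u_t\in\mathbb R^b$ are $O^*(1)$. Then

$$\mathrm{cost}(c_1,\dots,c_k)=\Gamma+\Phi(u)+K\sum_t|y_t|^2+O^*(\varepsilon).$$

*Proof.* Cloud $t$ is served by $c_t$, and $c_t-B_t=\varepsilon^2(y_t,u_t-g_t)$. By (4), the cloud costs

$$2dWR^z+K|y_t|^2+K|u_t-g_t|^2+O^*(\varepsilon^2).$$

Now fix a hinge $h=(i,j,v,m,w)$. We have $p_h-A_t=(0,0,\mu v/\varepsilon)+O^*(1)$. Together with (6), this gives

$$|p_h-c_t|^2=\rho_h^2+(t-i)^2(t-j)^2+2\varepsilon\mu\Bigl(m\,\frac{j-t}{j-i}-v\cdot u_t\Bigr)+O^*(\varepsilon^2).$$

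The term $(t-i)^2(t-j)^2$ is $0$ for $t\in\{i,j\}$ and at least $1$ otherwise. The terms after it are $O^*(\varepsilon)$. So the nearest center is $c_i$ or $c_j$, and

$$\min_t|p_h-c_t|^2=\rho_h^2+\frac{2\varepsilon\mu}{w}\,h(u)+O^*(\varepsilon^2).$$

For $\rho\ge1$ and $|\xi|\le1/2$, Taylor's theorem gives

$$(\rho^2+\xi)^{z/2}=\rho^z+\tfrac z2\rho^{z-2}\bigl(\xi+O(\xi^2)\bigr).$$

By the choice of $W_h$, the point $p_h$ therefore costs

$$W_h\rho_h^{\,z}+h(u)+O^*(\varepsilon).$$

Sum over all clouds and hinges, and use (1). ∎

Now fix $\varepsilon=(kdq)^{-C_1}$, where $C_1$ is a sufficiently large integer depending only on $z$. We may assume that the error in Lemma 8 is at most $0.01$ for the displacements arising in Lemma 6(a) and Lemma 7. Let $\mathrm{OPT}_w$ be the optimum of the weighted instance.

If the rook instance is satisfiable, apply Lemma 8 with $y=0$ and with $u$ from Lemma 6(a). If it is unsatisfiable, apply Lemmas 7, 8 and 6(b) to an optimal solution. We obtain

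$$\text{satisfiable}\Rightarrow\mathrm{OPT}_w\le\Gamma+0.01,\qquad\text{unsatisfiable}\Rightarrow\mathrm{OPT}_w\ge\Gamma+0.1.\tag{7}$$

### 4.4 Removing the weights

With $\varepsilon$ fixed, the number of weighted points, their coordinates, their weights and $\Gamma$ are all $O^*(1)$. The total weight $\Omega$ lies between $1$ and poly. These numbers involve only rationals and square roots, so they can be computed to any inverse-polynomial accuracy in polynomial time.

For each weighted point $x$, of weight $W_x$, choose an integer $n_x\ge0$ so that

$$\sum_xn_x=n\qquad\text{and}\qquad|n_x-nW_x/\Omega|\le2.$$

Replace $x$ by $n_x$ points of the grid $n^{-3}\mathbb Z^d$ within distance $1/n$ of $x$, keeping all $n$ new points distinct. To do this, round $x$ to the grid and move at most $n$ grid steps along the first axis. Call the resulting set $P'$.

A ball of radius poly contains both instances, and hence contains optimal centers for both. For centers in this ball, $\Omega/n$ times the cost on $P'$ differs from the weighted cost by $O^*(1/n)$. For $C$ large enough, it follows that

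$$\Bigl|\frac\Omega n\,\mathrm{OPT}(P')-\mathrm{OPT}_w\Bigr|\le0.01 .$$

Let $P=n^3P'$. Its coordinates are integers of absolute value at most $n^4$. Put $\nu=\Omega/n^{3z+1}$, and compute a rational $\tau$ with

$$\Gamma+0.02\le\nu\tau\le\Gamma+0.03.$$

By (7), a satisfiable instance has $\nu\,\mathrm{OPT}(P)\le\Gamma+0.02\le\nu\tau$. An unsatisfiable instance has

$$\nu\,\mathrm{OPT}(P)\ge\Gamma+0.09>(1+1/n)\,\nu\tau,$$

because $\Gamma=O^*(1)$ and $n\ge(kdq)^C$. This proves Proposition 5. ∎

## 5. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* Let $C\ge3$ be the constant of Proposition 5, enlarged so that Lemma 4 also runs in time $O(n^C)$. Set

$$\gamma=\frac1{3C},\qquad\delta=\frac{s_*}{2064\,C},\qquad D_0=\frac C\delta.$$

Suppose that an algorithm with running time $O(n^{\delta kd})$ exists. Given an $N$-vertex graph of maximum degree at most 4, find the least $n\ge2$ with

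$$D(n)\log_2n\ge258\,CN.$$

Write $D=D(n)$. Since $n\to\infty$ as $N\to\infty$, we may assume that $n$ is large. By minimality,

$$D\log_2n\le8D(n-1)\log_2(n-1)<2064\,CN.\tag{8}$$

Apply Lemma 4 with $a=k-1$ and $b=d-2$. Since $ab\ge D/6$, we get $q\le2^{15}\cdot2^{86N/D}$. Each of $D^C$, $2^{15C}$ and $2^{86CN/D}$ is at most $n^{1/3}$. Hence $n\ge(kdq)^C$, and Proposition 5 applies.

The assumed algorithm now decides 3-colorability in total time $O(n^C+n^{\delta D})=O(n^{\delta D})$. By (8) this is $O(2^{s_*N})$, contradicting the Fact. ∎

*Proof of Corollary 2.* Multicolored Clique with $t$ color classes is W[1]-hard. It is both a $(1,t)$-rook instance and a $(t,1)$-rook instance. Proposition 5 gives polynomial-time reductions to $(k,d)=(2,t+2)$ and to $(k,d)=(t+1,3)$. ∎

**Remark.** The improvement over [KM] does not depend on using a stronger hypothesis. Almost ETH says that sparse 3-SAT has no $O(2^{N^{1-\beta}})$ algorithm for any $\beta\in(0,1)$. In the setting of Theorem 1, suppose also that $kd\ge\log_2n$. By (8), an $n^{(kd)^{1-\beta}}$ algorithm would solve the coloring problem, and hence sparse 3-SAT, in time $2^{O(N^{1-\beta/2})}$. So Almost ETH excludes the exponent $(kd)^{1-\beta}$.

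## 6. Nonnegative rank: proof of Theorem 3

We reduce from an $(a,a)$-rook instance whose domains are nonempty subsets of $[q]$. Notation is local to this section. Here *poly* means $(aq)^{O(1)}$, and a *line* of a matrix is a row or a column. We write $\mathbf 1$ for the all-ones vector and $J$ for the all-ones matrix.

### Step 1: inscribed polygons

We use the polygons and the pair-excluding inequalities of [KKW] directly. For $s\in[q]$, let

$$p_s=\Bigl(\frac{1-s^2}{1+s^2},\ \frac{2s}{1+s^2}\Bigr).$$

These are unit vectors, and for $s\ne t$,

$$1-p_s\cdot p_t=\frac{2(s-t)^2}{(1+s^2)(1+t^2)}\ \ge\ \eta:=\frac1{2q^4}.$$

For a cell $c$, let $P_c$ be the convex hull of the $p_s$ with $s$ in the domain of $c$.

The unknowns are two real $2a\times2a$ matrices $\hat X$ and $\hat Y$. For each cell $c=(i,\alpha)$, require

$$\hat X_{2i-1,2\alpha}=\hat X_{2i,2\alpha}\qquad\text{and}\qquad\hat X_{2i,2\alpha}=\hat X_{2i,2\alpha-1}.$$

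The point $\xi_c=(\hat X_{2i-1,2\alpha-1},\hat X_{2i-1,2\alpha})$ can then be read both from row $2i-1$ and from column $2\alpha-1$. Put $\zeta_c=(\hat Y_{2\alpha-1,2i-1},\hat Y_{2\alpha-1,2i})$. Impose the following further constraints:

- $\xi_c,\zeta_c\in P_c$ for every cell $c$;
- $p_s\cdot\xi_c+p_t\cdot\xi_{c'}\le2-\eta$ whenever $(s,t)$ is forbidden for adjacent cells $c,c'$;
- $(\hat Y\hat X)_{2\alpha-1,2\alpha-1}=\sum_{i=1}^a\zeta_{(i,\alpha)}\cdot\xi_{(i,\alpha)}\ge a$ for every $\alpha$.

By Cauchy–Schwarz, the last constraints force each $\xi_c$ to be a unit vector, and hence a vertex of $P_c$. The second group of constraints then says exactly that these vertices form a satisfying assignment. Conversely, a satisfying assignment gives a solution with $\zeta_c=\xi_c$ and all entries in $[-1,1]$.

Each linear constraint involves a single line of $\hat X$ or $\hat Y$. There are poly many constraints, and each can be written with integer coefficients of size poly.

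### Step 2: nonnegative coefficients

Enlarge both matrices to size $m=2a+2$. Require that row and column $m$ of $\hat X$ vanish, that row and column $m-1$ of $\hat Y$ vanish, and that all line sums are zero. This leaves the constrained entries of $\hat Y\hat X$ unchanged. A solution with entries in $[-1,1]$ extends to one with entries in $[-\Lambda,\Lambda]$, where $\Lambda=4a^2$.

Substitute

$$X=\frac{\hat X+\Lambda J}{m\Lambda},\qquad Y=\frac{\hat Y+\Lambda J}{m\Lambda}.$$

All line sums become $1$, and $YX=(\hat Y\hat X+m\Lambda^2J)/(m\Lambda)^2$.

The line-sum conditions are equivalent to requiring every column sum to be at least $1$ and every row sum to be at most $1$. Given these conditions, we may add a large multiple of a line sum to any inequality on that line, and then rescale. We obtain an equivalent system in which every constraint has one of the forms

$$(X^Tw)_i\ge c,\quad(Y^Tw)_i\ge c,\quad(Xw)_i\le c,\quad(Yw)_i\le c,\quad(YX)_{ii}\ge c,$$

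with $w\in[0,1]^m$ and $c\in[0,1]$. Each constraint has a common denominator of size poly.

If this system has a real solution, the rook instance is satisfiable. If the rook instance is satisfiable, the system has a solution with $X$ and $Y$ doubly stochastic.

### Step 3: the matrix

Let $r=3m$. Following Vavasis [Vav], we view an exact factorization as a change of basis. Consider the block matrices

$$T=\begin{pmatrix}I&0&0\\J&I&0\\J&J&I\end{pmatrix},\quad Q=\begin{pmatrix}I&0&0\\X&I&0\\Z&Y&I\end{pmatrix},\quad Q^{-1}=\begin{pmatrix}I&0&0\\-X&I&0\\YX-Z&-Y&I\end{pmatrix}.\tag{9}$$

Start with $A=I_r$ and $B=T$. For each constraint, append a row to $A$ or a column to $B$ as in the following tables, where $f=\mathbf 1-(1-c)e_i$.

| Constraint | New row of $A$ | Its row in $AQ$ |
|---|---|---|
| $(X^Tw)_i\ge c$ | $(-ce_i,\ w,\ 0)$ | $(X^Tw-ce_i,\ w,\ 0)$ |
| $(Y^Tw)_i\ge c$ | $(c\mathbf 1,\ -ce_i,\ w)$ | $(c(\mathbf 1-X^Te_i)+Z^Tw,\ Y^Tw-ce_i,\ w)$ |

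| Constraint | New column of $B$ | Its column in $Q^{-1}B$ |
|---|---|---|
| $(Xw)_i\le c$ | $(w,\ f,\ \mathbf 1)$ | $(w,\ f-Xw,\ (YX-Z)w+\mathbf 1-Yf)$ |
| $(Yw)_i\le c$ | $(0,\ w,\ f)$ | $(0,\ w,\ f-Yw)$ |
| $(YX)_{ii}\ge c$ | $(e_i,\ \mathbf 1,\ \mathbf 1-ce_i)$ | $(e_i,\ \mathbf 1-Xe_i,\ (YX-Z)e_i-ce_i+\mathbf 1-Y\mathbf 1)$ |

The matrix $M=AB$ contains $T$ as a submatrix, so it has rank $r$.

**Claim.** $M$ is a product of two nonnegative matrices with inner dimension $r$ if and only if the rook instance is satisfiable.

*Proof.* Suppose that the instance is satisfiable. Take a doubly stochastic solution $X,Y$ and put $Z=0$. Then $Q\ge0$. The blocks of $Q^{-1}T$ are $0$, $I$, $J-X$, $J-Y$ and $YX$, so $Q^{-1}T\ge0$. All vectors in the last columns of the tables are also nonnegative. Hence $M=(AQ)(Q^{-1}B)$ is a nonnegative factorization.

Conversely, let $M=UH$ with $U,H\ge0$ and inner dimension $r$. Let $Q$ consist of the first $r$ rows of $U$, and let $R$ consist of the first $r$ columns of $H$. Then $T=QR$, so $Q$ and $R$ are invertible. From $B=QH$ and $AT=UR$ we get $H=Q^{-1}B$ and $U=AQ$.

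Since $T_{ii}=1$, each $i$ has an index $\pi(i)$ with $Q_{i,\pi(i)}R_{\pi(i),i}>0$. If $\pi(i)=\pi(j)$ for some $i\ne j$, then both $T_{ij}$ and $T_{ji}$ are positive, which is false. So $\pi$ is a permutation. After permuting and rescaling the inner index, we may assume that $Q_{ii}=1$ and $R_{ii}>0$ for all $i$.

The inequality $Q_{ij}R_{jj}\le T_{ij}$ now shows that $Q$ vanishes wherever $T$ does. Thus $Q$ has the form (9), with $X,Y,Z\ge0$.

By the tables, $AQ\ge0$ and $Q^{-1}B\ge0$ imply all the linear constraints. In particular, $Y\mathbf 1=\mathbf 1$. The last table entry then gives $(YX)_{ii}\ge c+Z_{ii}\ge c$. So $X,Y$ solve the system, and the rook instance is satisfiable. ∎

### Step 4: the lower bound

If $M$ has a negative entry, the Claim shows that the instance is unsatisfiable. Otherwise, clear denominators separately in each row of $A$ and each column of $B$. This changes neither the rank nor the nonnegative rank. It yields a nonnegative integer matrix of rank $6a+6$ whose dimensions and entries are at most poly.

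Now fix any $r\ge24$ and put $a=\lfloor r/6\rfloor-1\ge r/12$. Apply Lemma 4 with $b=a$, and answer "no" if a domain is empty. Otherwise build the matrix above and take its direct sum with $I_{r-6a-6}$. This adds the same amount to the rank and to the nonnegative rank.

The construction time, the dimensions and the entries are all $O(2^{C'N/r^2})$, for an absolute constant $C'$. An $O(n^{\delta r^2})$ algorithm would therefore decide 3-colorability in time $O(2^{C'N/r^2}+2^{C'\delta N})$. For $\delta=s_*/C'$ and $r^2\ge C'/s_*$, this contradicts the Fact. ∎

## References

- [AGKM] S. Arora, R. Ge, R. Kannan, A. Moitra. Computing a nonnegative matrix factorization – provably. STOC 2012.
- [BFX] Bai, Fomin, Xu. Exact Euclidean k-means: Faster in the plane, hard beyond it. 2026.
- [CKSS] V. Cohen-Addad, Karthik C. S., D. Saulpic, C. Schwiegelshohn. Near-optimal bounds for parameterized Euclidean k-means. SoCG 2026; arXiv:2603.28268.
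- [Clo] C. Clos. A study of non-blocking switching networks. Bell System Technical Journal 32, 1953.
- [CMRR] V. Cohen-Addad, A. de Mesmay, E. Rotenberg, A. Roytman. The bane of low-dimensionality clustering. SODA 2018; arXiv:1711.01171.
- [D+] A. Das et al. Parameterized complexity of $L_p$-Lipschitz constants for input convex neural networks and $L_p$-norm maximization over zonotopes. arXiv:2608.24865.
- [DJ] P. Dewasurendra, S. Jayawardhana. Convex networks remain hard to certify: Dimension-accuracy barriers for Lipschitz constants. arXiv:2608.16150.
- [FGHS] V. Froese, M. Grillo, C. Hertrich, M. Stargalla. Parameterized hardness of zonotope containment and neural network verification. ICLR 2026.
- [GJS] M. Garey, D. Johnson, L. Stockmeyer. Some simplified NP-complete graph problems. Theoretical Computer Science 1, 1976.
- [IKI] M. Inaba, N. Katoh, H. Imai. Applications of weighted Voronoi diagrams and randomization to variance-based k-clustering. SoCG 1994.
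- [IPZ] R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? Journal of Computer and System Sciences 63, 2001.
- [KKW] C. Knauer, S. König, D. Werner. Fixed parameter complexity and approximability of norm maximization. arXiv:1307.6414.
- [KM] Karthik C. S., D. Minzer. Almost optimal lower bounds under Almost ETH for approximating Euclidean k-means. arXiv:2611.14892.
- [Mar] D. Marx. Can you beat treewidth? Theory of Computing 6, 2010.
- [Moi] A. Moitra. An almost optimal algorithm for computing nonnegative rank. SIAM Journal on Computing 45, 2016.
- [Tan] J. Tan. Subexponential algorithms for continuous Euclidean k-means in subpolylogarithmic dimension. arXiv:2611.25305.
- [Vav] S. Vavasis. On the complexity of nonnegative matrix factorization. SIAM Journal on Optimization 20, 2009.
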